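\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\mf}{\mathfrak}
\newcommand{\dvol}{\,d\mathrm{vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Berezin-Li-Yau inequalities on symmetric spaces]
{Sharp Berezin-Li-Yau inequalities on complex, quaternionic and Cayley
hyperbolic spaces and on symmetric spaces of higher rank}
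\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a symmetric space of noncompact type, we ask whether the Dirichlet
eigenvalues of an arbitrary open set of finite volume, measured from the bottom
of the spectrum of the whole space, satisfy the Berezin-Li-Yau inequality with
the Euclidean constant. We prove that they do on the complex and quaternionic
hyperbolic spaces, on the Cayley hyperbolic plane and on all Damek-Ricci spaces.
We prove the same in higher rank whenever the restricted root system is reduced
and no factor belongs to $E_{7(-5)}$ or $E_{8(-24)}$. Neither the constant nor
the spectral shift can be improved. The main step is to strengthen the
inequality to a weighted one that is inherited by suitable semidirect products,
and to apply this along a factorization of the Iwasawa group. We also obtain
Lieb-Thirring inequalities of order $\g\geq3/2$ with the sharp constant and the
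sharp shift on all symmetric spaces of noncompact type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\X=G/K$ be a Riemannian symmetric space of noncompact type and of dimension
$N$. We write $\Delta_{\X}$ for its Laplace-Beltrami operator and $\rho_{\X}$
for the length of the half-sum of the positive restricted roots, counted with
multiplicity. The spectrum of $-\Delta_{\X}$ is $[\rho_{\X}^{2},\infty)$. For
the complex, quaternionic and Cayley hyperbolic spaces, with sectional
curvatures ranging over $[-4,-1]$, we have
\[
\rho_{\X}=\begin{cases}
n,&\X=H_{\mathbb C}^{n},\\
2n+1,&\X=H_{\mathbb H}^{n},\\
11,&\X=H_{\mathbb O}^{2}.
\end{cases}
\]
Given an open set $\Omega\subset\X$ of finite volume $|\Omega|$, let
$\la_{1}(\Omega)\leq\la_{2}(\Omega)\leq\cdots$ be the Dirichlet eigenvalues of
$-\Delta_{\X}$ in $\Omega$. This paper is about the inequality
\begin{equation}\label{eq:BLY}
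\sum_{j}\big(\Lambda+\rho_{\X}^{2}-\la_{j}(\Omega)\big)_{+}^{\g}
\leq L_{\g,N}\,|\Omega|\,\Lambda^{\g+\frac N2},\qquad \Lambda>0,
\end{equation}
where
\[
L_{\g,N}=\frac{1}{(2\pi)^{N}}\int_{\R^{N}}(1-|\xi|^{2})_{+}^{\g}\,d\xi
=\frac{\Gamma(\g+1)}{(4\pi)^{N/2}\,\Gamma(\g+1+\frac N2)}.
\]
By Weyl's law, $L_{\g,N}$ cannot be replaced by a smaller constant. Since
$\inf_{\Omega}\la_{1}(\Omega)=\rho_{\X}^{2}$, letting $\Lambda\to0$ shows that
$\rho_{\X}^{2}$ cannot be replaced by a larger number. The inequality becomes
stronger as $\g$ decreases. The case $\g=0$ is the analogue of P\'olya's
conjecture. Our main interest is the case $\g=1$, which is equivalent to a
sharp lower bound for sums of eigenvalues.

\subsection{The Euclidean case}
The model for \eqref{eq:BLY} is the theorem of Berezin \cite{Be} and of Li and
Yau \cite{LY}.

\begin{theoremalph}
Let $\g\geq1$ and let $\Omega\subset\R^{N}$ be an open set of finite measure.
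Then
$\sum_{j}(\Lambda-\la_{j}(\Omega))_{+}^{\g}\leq
L_{\g,N}|\Omega|\Lambda^{\g+N/2}$ for every $\Lambda>0$.
\end{theoremalph}

For $\g\geq3/2$, Laptev and Weidl \cite{LW} showed that $L_{\g,N}$ is also the
best constant in the Lieb-Thirring inequality \cite{LT} for arbitrary
potentials. They argued by induction on the dimension, starting from the
following result.

\begin{theoremalph}\label{thm:LW}
Let $\g\geq3/2$ and let $t\mapsto\mathcal W(t)$ be a measurable family of
nonnegative compact operators on a separable Hilbert space $\mathcal K$, with
$\tr\mathcal W^{\g+1/2}\in L^{1}(\R)$. Then, on $L^{2}(\R;\mathcal K)$,
\[
\tr\Big(-\frac{d^{2}}{dt^{2}}-\mathcal W\Big)_{-}^{\g}
\leq L_{\g,1}\int_{\R}\tr\mathcal W(t)^{\g+\frac12}\,dt .
\]
\end{theoremalph}

\subsection{Earlier results on symmetric spaces}
Strichartz \cite{St} carried the argument of Li and Yau over to homogeneous
spaces. On $\X$ his result is equivalent to the following, in which
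$C_{\X}|\mathbf c(\la)|^{-2}d\la$ is the spherical Plancherel measure on
$\mf a^{*}$.

\begin{theoremalph}\label{thm:St}
For every open set $\Omega\subset\X$ of finite volume and every $\Lambda>0$,
\[
\sum_{j}\big(\Lambda+\rho_{\X}^{2}-\la_{j}(\Omega)\big)_{+}
\leq|\Omega|\,C_{\X}\int_{\mf a^{*}}(\Lambda-|\la|^{2})_{+}
|\mathbf c(\la)|^{-2}\,d\la .
\]
\end{theoremalph}

This implies \eqref{eq:BLY} when the root system is reduced and all
multiplicities are $1$ or $2$ (see Lemma \ref{lem:small}). In general it does
not. In rank one, for instance, the right side is of order $\Lambda^{5/2}$ as
$\Lambda\to0$, whereas \eqref{eq:BLY} requires $\Lambda^{1+N/2}$. The ratio of
the two bounds is therefore unbounded on every rank one space with $N\geq4$.

On the real hyperbolic spaces $H_{\R}^{n}$, Ilyin, Laptev and Weinmann
\cite{ILW} proved Lieb-Thirring inequalities for the eigenvalues below
$\rho_{\X}^{2}$ and deduced a bound of P\'olya type. Dai and Zhao \cite{DZ}
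proved the shifted P\'olya inequality for geodesic balls in $H_{\R}^{n}$. For
general open sets they obtained \eqref{eq:BLY} with $\g=1$ when $n=2,3$, and a
version with a smaller shift when $n\geq4$; the inequality with the full shift
appears there as Conjecture 2. Our concern is the corresponding question on
the spaces of nonconstant curvature. For these we know of no result with $\g=1$
and the sharp constant that goes beyond Theorem \ref{thm:St}.

\subsection{Our main results}
We begin with rank one.

\begin{theorem}\label{thm:rank-one}
Let $\X$ be $H_{\mathbb C}^{n}$, $H_{\mathbb H}^{n}$ or $H_{\mathbb O}^{2}$.
Then \eqref{eq:BLY} holds for every $\g\geq1$ and every open set
$\Omega\subset\X$ of finite volume. The same is true on every Damek-Ricci space
$\X$, with $\rho_{\X}^{2}$ the bottom of the spectrum of $-\Delta_{\X}$.
\end{theorem}

In higher rank we have to set aside the irreducible spaces of the groups
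\begin{equation}\label{eq:list}
\begin{gathered}
SU(p,q),\ Sp(p,q)\quad(2\leq p<q),\qquad SO^{*}(4\ell+2)\quad(\ell\geq2),\\
E_{6(-14)},\qquad E_{7(-5)},\qquad E_{8(-24)}.
\end{gathered}
\end{equation}
Apart from the last two, these are the irreducible spaces of rank at least two
whose restricted root system is not reduced.

\begin{theorem}\label{thm:higher}
Let $\X$ be a symmetric space of noncompact type, of any rank, with no
irreducible factor in the list \eqref{eq:list}. Then \eqref{eq:BLY} holds for
every $\g\geq1$ and every open set $\Omega\subset\X$ of finite volume.
\end{theorem}

The irreducible spaces of higher rank that are covered and have a root of
multiplicity greater than $2$ are those of $SO_{0}(p,q)$ with $q\geq p+3$,
$SL(n,\mathbb H)$, $Sp(p,p)$, $SO^{*}(4\ell)$, $E_{6(-26)}$ and $E_{7(-25)}$.
All factors of rank one, the real ones included, are allowed. In terms of sums
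of eigenvalues, the two theorems read as follows.

\begin{corollary}\label{cor:LY}
Let $\X$ and $\Omega$ be as in Theorem \ref{thm:rank-one} or Theorem
\ref{thm:higher}, and let $\omega_{N}$ be the volume of the unit ball of
$\R^{N}$. Then, for every $k\geq1$,
\[
\frac1k\sum_{j=1}^{k}\la_{j}(\Omega)\geq\rho_{\X}^{2}
+\frac{4\pi^{2}N}{N+2}\Big(\frac{k}{\omega_{N}|\Omega|}\Big)^{\frac2N}.
\]
\end{corollary}

We derive these results from a stronger one. By a \emph{weight} we mean a
positive measurable function $V$ such that $V$ and $1/V$ are locally bounded.
The max-min values of the eigenvalue problem
$(\Delta_{\X}+\rho_{\X}^{2}+\Lambda)f=aVf$ are
\begin{equation}\label{eq:aj}
a_{j}=\sup_{\substack{F\subset C_{0}^{\infty}(\X)\\ \dim F=j}}\
\min_{0\neq f\in F}
\frac{\int_{\X}\big((\Lambda+\rho_{\X}^{2})|f|^{2}-|\nabla f|^{2}\big)\dvol}
{\int_{\X}V|f|^{2}\dvol}.
\end{equation}

\begin{theorem}\label{thm:weighted}
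Let $\X$ be as in Theorem \ref{thm:rank-one} or Theorem \ref{thm:higher}. For
all $\g\geq1$, all $\Lambda>0$ and all weights $V$,
\[
\sum_{j}(a_{j})_{+}^{\g}\leq
L_{\g,N}\,\Lambda^{\g+\frac N2}\int_{\X}V^{-\g}\dvol .
\]
\end{theorem}

The point of the weight is that it permits an induction. We identify $\X$ with
a solvable group and factor this group into semidirect products. An abelian
factor of dimension $d$ is removed by the Fourier transform. What it leaves
behind is a potential that is quadratic in the dual variable, and a change of
scale absorbs this potential into the weight while raising $\g$ to $\g+d/2$. A
factor of Heisenberg type is first compared with an abelian one by convexity.

Several ingredients come from earlier work. The exchange of dimensions for
Riesz order is due to Laptev \cite{La} and Laptev and Weidl \cite{LW}. Treating
the coupling constant as the spectral parameter is the Birman-Schwinger point
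of view. The comparison of Landau levels with the free spectrum goes back to
Erd\H{o}s, Loss and Vougalter \cite{ELV}; see also \cite{FLW}.

Our last result holds without exceptions, but needs $\g\geq3/2$. Its proof
follows the scheme of \cite{LW}, which was applied to $H_{\R}^{n}$ in
\cite{ILW}.

\begin{theorem}\label{thm:LT}
Let $\X$ be any symmetric space of noncompact type or any Damek-Ricci space.
If $\g\geq3/2$ and $0\leq\Phi\in L^{\g+N/2}(\X)$, then
\[
\tr\big(-\Delta_{\X}-\rho_{\X}^{2}-\Phi\big)_{-}^{\g}
\leq L_{\g,N}\int_{\X}\Phi^{\g+\frac N2}\dvol .
\]
In particular \eqref{eq:BLY} holds on $\X$ for $\g\geq3/2$, and the constant and
the shift are optimal.
\end{theorem}

We do not settle \eqref{eq:BLY} for $1\leq\g<3/2$ on spaces with a factor in
\eqref{eq:list}. The factorization used in Section \ref{sec:proofs} does not
apply to them.

Section \ref{sec:prelim} contains the facts we need about solvable groups,
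densities of states and weighted Riesz means. Section \ref{sec:ext} proves the
extension theorem on which the induction rests. Theorems \ref{thm:rank-one},
\ref{thm:higher} and \ref{thm:weighted} and Corollary \ref{cor:LY} are proved
in Section \ref{sec:proofs}, and Theorem \ref{thm:LT} in Section \ref{sec:LT}.

\section{Preliminaries}\label{sec:prelim}

Inner products are linear in the second variable. We shall often use the
identity
\begin{equation}\label{eq:LL}
L_{\g,d}\,L_{\g+\frac d2,N}=L_{\g,N+d},
\end{equation}
which is immediate from the definition. Note that $L_{\g,0}=1$.

\subsection{Solvable groups}
Let $S$ be a simply connected solvable Lie group with a left-invariant metric.
Let $E_{1},\dots,E_{N}$ be an orthonormal basis of its Lie algebra $\mf s$,
regarded as left-invariant vector fields. Put
\[
\tau_{j}=\tr\ad E_{j},\qquad \rho_{S}^{2}=\frac14\sum_{j}\tau_{j}^{2},\qquad
\delta(x)=\det\Ad(x),\qquad d\mu=\delta\dvol .
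\]
The Riemannian measure is a left Haar measure and $\mu$ is a right Haar measure.
Hence $\int E_{j}\varphi\,d\mu=0$ for $\varphi\in C_{0}^{\infty}(S)$. Since
$E_{j}\delta=\tau_{j}\delta$, the substitution $f=\delta^{1/2}u$ gives
$|f|^{2}\dvol=|u|^{2}d\mu$ and
\begin{equation}\label{eq:shift}
\begin{split}
\int_{S}\big(|\nabla f|^{2}-\rho_{S}^{2}|f|^{2}\big)\dvol
&=\int_{S}\Big(\sum_{j}\big|E_{j}u+\tfrac12\tau_{j}u\big|^{2}
-\rho_{S}^{2}|u|^{2}\Big)d\mu\\
&=\int_{S}|\nabla u|^{2}\,d\mu .
\end{split}
\end{equation}
This is the usual passage to the distinguished Laplacian (see \cite{CGHM}).

Suppose that $\mf s=\mf s'\oplus\mf u$ is an orthogonal sum of a subalgebra
$\mf s'$ and an ideal $\mf u$. The corresponding subgroups $S'$ and $U$ are
simply connected, and $(s,x)\mapsto xs$ is a diffeomorphism of $S'\times U$
onto $S$. In these coordinates a field $E\in\mf s'$ acts on $s$ alone, while
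$E\in\mf u$ acts on $x$ as the left-invariant field $\Ad(s)E$. Thus the metric
and the right Haar measure of $S$ are
\begin{equation}\label{eq:split}
g=g_{S'}\oplus g_{s},\qquad \mu=\mu_{S'}\otimes\mu_{U}.
\end{equation}
Here $g_{s}$ is the left-invariant metric $|\Ad(s)^{-1}\cdot|^{2}$ on $U$, and
$\mu_{S'}$, $\mu_{U}$ are right Haar measures.

By the Iwasawa decomposition, a symmetric space $\X$ of noncompact type is
isometric to such a group, with
\[
\mf s=\mf a\oplus\bigoplus_{\alpha\in\Sigma^{+}}\mf g_{\alpha}
\qquad\text{(orthogonal sum)}
\]
and $\rho_{S}=\rho_{\X}$; see \cite{He1}.

A two-step nilpotent Lie algebra $\mf v\oplus\mf z$ with an inner product, where
$\mf z$ is the centre and $\mf v=\mf z^{\perp}$, is of \emph{Heisenberg type} if
the maps $J_{z}$ defined by $\langle J_{z}v,v'\rangle=\langle z,[v,v']\rangle$
satisfy $J_{z}^{2}=-|z|^{2}$ on $\mf v$. A Damek-Ricci space is the group $S$
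with $\mf s=\R H\oplus\mf v\oplus\mf z$, an orthogonal sum in which $|H|=1$ and
$\ad H$ equals $\frac12$ on $\mf v$ and $1$ on $\mf z$. The bottom of its
spectrum is $\rho_{S}^{2}$ (see \cite{DR}). In a symmetric space of rank one
with positive roots $\alpha$ and $2\alpha$, the algebra
$\mf g_{\alpha}\oplus\mf g_{2\alpha}$ is of Heisenberg type once the metric is
suitably scaled \cite{CDKR}.

\subsection{Two densities of states}\label{sub:dos}
Let $U$ be $\R^{d}$ or a group of Heisenberg type, and let $dx$ be Lebesgue
measure in exponential coordinates. We attach to $U$ a space $\Xi$, a
projection-valued measure $P$ on $\Xi$ acting in $L^{2}(U)$, and a locally
finite measure $\nu$ on $\Xi$.

If $U=\R^{d}$, then $\Xi=\R^{d}$, $P$ is the spectral measure of $-i\nabla$, and
$d\nu=(2\pi)^{-d}d\xi$.

Suppose that $U$ is of Heisenberg type, with $\dim\mf v=2m$ and $\dim\mf z=k$.
Let $\mathcal L=-\sum X_{j}^{2}$, where the $X_{j}$ form an orthonormal basis of
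$\mf v$. We take $\Xi=[0,\infty)\times\R^{k}$, and $P$ is the joint spectral
measure of $\mathcal L$ and $-i\nabla_{z}$. At frequency $\zeta\neq0$, the
Fourier transform in $z$ turns $\mathcal L$ into a sum of $m$ planar Landau
Hamiltonians with field strength $|\zeta|$. Each has the levels $(2l+1)|\zeta|$,
$l=0,1,2,\dots$, and each level has density $|\zeta|/2\pi$. Accordingly we
define $\nu$ by
\begin{equation}\label{eq:nu}
\int_{\Xi}\varphi\,d\nu=\frac{1}{(2\pi)^{m+k}}\int_{\R^{k}}
\sum_{l\in\mathbb N_{0}^{m}}
\varphi\big((2|l|+m)|\zeta|,\zeta\big)\,|\zeta|^{m}\,d\zeta ,
\end{equation}
where $|l|=l_{1}+\dots+l_{m}$.

In both cases, if $\varphi$ is a bounded Borel function with compact support,
then $\varphi(P)=\int\varphi\,dP$ is a convolution operator. By the Plancherel
formula its kernel has squared $L^{2}$-norm $\int|\varphi|^{2}d\nu$. Let
$\phi,\psi\in L^{2}(U)\cap L^{\infty}(U)$ act by multiplication. Then
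$\varphi(P)\phi$ and $\mathbf 1_{\operatorname{supp}\varphi}(P)\psi$ are
Hilbert-Schmidt operators, and computing their inner product from the kernels
gives
\begin{equation}\label{eq:trace}
\tr\big(\overline{\psi}\,\varphi(P)\,\phi\big)
=\int_{\Xi}\varphi\,d\nu\int_{U}\overline{\psi}\phi\,dx .
\end{equation}

\subsection{Weighted Riesz means}
Let $(M,g,\mu)$ be a Riemannian manifold of dimension $N\geq0$ together with a
smooth positive measure. For $\Lambda>0$ and $u\in C_{0}^{\infty}(M)$ set
\[
q_{\Lambda}(u)=\int_{M}\big(\Lambda|u|^{2}-|\nabla u|^{2}\big)d\mu .
\]
If $q$ is a quadratic form and $c$ is a real locally bounded measurable
function, then $q-c$ denotes the form $q(u)-\int c|u|^{2}d\mu$. All forms below
are of the type $q_{\Lambda}-c$.

Let $V$ be a weight. For a finite-dimensional subspace
$F\subset C_{0}^{\infty}(M)$, let $q_{F,V}$ be the self-adjoint operator on $F$
that represents $q$ in the inner product of $L^{2}(V\,d\mu)$. For $\g\geq1$
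define
\[
R_{\g}(q;V)=\sup_{F}\,\tr\,(q_{F,V})_{+}^{\g}\in[0,\infty].
\]
The $j$-th largest eigenvalue of $q_{F,V}$ increases with $F$. Call its supremum
$a_{j}(q;V)$. Then $R_{\g}(q;V)=\sum_{j}a_{j}(q;V)_{+}^{\g}$. Let $n_{+}(q)$ be
the supremum of the dimensions of the subspaces on which $q$ is positive
definite. The number of $j$ with $a_{j}(q;V)>a$ equals $n_{+}(q-aV)$, and so
\begin{equation}\label{eq:layer}
R_{\g}(q;V)=\g\int_{0}^{\infty}a^{\g-1}\,n_{+}(q-aV)\,da .
\end{equation}
When the form and the weight depend continuously on finitely many parameters,
as they do below, $n_{+}$ and $R_{\g}$ are lower semicontinuous in these
parameters. In particular they are measurable.

\begin{definition}
We say that $(M,g,\mu)$ has \emph{property} (B) if
\[
R_{\g}(q_{\Lambda};V)\leq L_{\g,N}\,\Lambda^{\g+\frac N2}\int_{M}V^{-\g}\dvol
\]
for all $\g\geq1$, all $\Lambda>0$ and all weights $V$. A solvable group with a
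left-invariant metric has property (B) if this holds with $\mu$ a right Haar
measure.
\end{definition}

The integral on the right is taken with the Riemannian measure, not with $\mu$.
Multiplying $\mu$ by a constant changes nothing. A point has property (B), since
both sides are then equal to $(\Lambda/V)^{\g}$.

Finally, we recall the trace inequality of Lieb and Thirring
\cite[Appendix B]{LT}; see also Araki \cite{Ar}.

\begin{theoremalph}\label{thm:ALT}
If $\theta$ and $T$ are bounded nonnegative operators on a separable Hilbert
space and $\g\geq1$, then
$\tr\,(\theta T\theta)^{\g}\leq\tr\,(\theta^{\g}T^{\g}\theta^{\g})$.
\end{theoremalph}

\section{The Extension Theorem}\label{sec:ext}

Fix $(M,g,\mu)$ of dimension $N$. Let $U$ be a Lie group of dimension $d$, and
let $g_{s}$, $s\in M$, be a smooth family of left-invariant metrics on $U$. We
denote by $c_{s}$ the quadratic form on $\mf u^{*}\cong\R^{d}$ that is dual to
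$g_{s}$. We consider two situations.
\begin{itemize}
\item[(a)] $U=\R^{d}$, and the $g_{s}$ are arbitrary.
\item[(b)] $U$ is of Heisenberg type, $d=2m+k$, and
$c_{s}(\eta,\zeta)=b_{1}(s)|\eta|^{2}+b_{2}(s)|\zeta|^{2}$ for
$(\eta,\zeta)\in\mf v^{*}\oplus\mf z^{*}$, with smooth positive functions
$b_{1}$ and $b_{2}$.
\end{itemize}
Put
\[
\widetilde M=M\times U,\qquad \widetilde g=g\oplus g_{s},\qquad
d\widetilde\mu=d\mu\,dx .
\]
The Riemannian measure of $\widetilde M$ is $(\det c_{s})^{-1/2}\dvol(s)\,dx$.

\begin{theorem}\label{thm:ext}
In both situations, if $(M,g,\mu)$ has property {\rm(B)}, then so does
$(\widetilde M,\widetilde g,\widetilde\mu)$.
\end{theorem}

For the rest of this section we fix $\g\geq1$ and $\Lambda>0$. We write $q$ and
$\widetilde q$ for the forms $q_{\Lambda}$ of $M$ and of $\widetilde M$. For
$\xi\in\R^{d}$, we denote by $c(\xi)$ the function $s\mapsto c_{s}(\xi)$ on $M$.

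\subsection{Averaging over the fibre}
Let $\Xi$, $P$ and $\nu$ be as in Section \ref{sub:dos}. For $\xi\in\Xi$ define a
function $\sigma_{\xi}$ on $M$ by
\[
\sigma_{\xi}=c(\xi)\quad\text{in case (a)},\qquad
\sigma_{(\kappa,\zeta)}=\kappa b_{1}+|\zeta|^{2}b_{2}\quad\text{in case (b)}.
\]
Then, for $h\in C_{0}^{\infty}(U)$ and $s\in M$,
\begin{equation}\label{eq:vertical}
\int_{U}|dh|_{g_{s}}^{2}\,dx
=\int_{\Xi}\sigma_{\xi}(s)\,d\langle h,P(\xi)h\rangle .
\end{equation}

\begin{lemma}\label{lem:average}
Let $V$ be a weight on $\widetilde M$, and let $F$ be a finite-dimensional
subspace of the algebraic tensor product
$C_{0}^{\infty}(M)\otimes C_{0}^{\infty}(U)$. Then there is a weight $W$ on $M$
such that
\begin{equation}\label{eq:W}
W(s)^{-\g}\leq\int_{U}V(s,x)^{-\g}\,dx
\end{equation}
and
\[
\tr\,(\widetilde q_{F,V})_{+}^{\g}
\leq\int_{\Xi}R_{\g}(q-\sigma_{\xi};W)\,d\nu(\xi).
\]
\end{lemma}

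\begin{proof}
Choose finite-dimensional spaces $E\subset C_{0}^{\infty}(M)$ and
$E'\subset C_{0}^{\infty}(U)$ with $F\subset E\otimes E'$. Let $C\subset M$ and
$C'\subset U$ be compact sets of positive measure that contain the supports of
the elements of $E$ and $E'$, respectively. Set
\[
W(s)=\Big(\int_{C'}V(s,x)^{-\g}dx\Big)^{-1/\g},\qquad
\theta(s,x)=\mathbf 1_{C\times C'}(s,x)\Big(\frac{W(s)}{V(s,x)}\Big)^{1/2}.
\]
Then $W$ is a weight satisfying \eqref{eq:W}, the function $\theta$ is bounded,
and
\begin{equation}\label{eq:theta}
\int_{U}\theta(s,x)^{2\g}\,dx=\mathbf 1_{C}(s).
\end{equation}

We work in $\mathcal H=\mathcal H_{0}\otimes L^{2}(U)$, where
$\mathcal H_{0}=L^{2}(M,W\,d\mu)$. Consider the self-adjoint operators
\[
B_{\xi}=(q-\sigma_{\xi})_{E,W}
\]
on the finite-dimensional space $E\subset\mathcal H_{0}$. They depend
continuously on $\xi$. They are negative definite outside a compact subset of
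$\Xi$, because $\sigma_{\xi}\to\infty$ uniformly on $C$ as $\xi\to\infty$. Hence
\[
T=\int_{\Xi}(B_{\xi})_{+}\otimes dP(\xi)
\]
is a bounded nonnegative operator on $E\otimes L^{2}(U)$. We extend it by zero
to $\mathcal H$. By \eqref{eq:vertical}, for $u\in E\otimes E'$ we have
\[
\widetilde q(u)
=\Big\langle u,\int_{\Xi}B_{\xi}\otimes dP(\xi)\,u\Big\rangle_{\mathcal H}
\leq\langle u,Tu\rangle_{\mathcal H}.
\]
The map $Ju=(V/W)^{1/2}u$ is an isometry from $F$, with the norm of
$L^{2}(V\,d\widetilde\mu)$, into $\mathcal H$. Since $u=\theta Ju$, we get
$\widetilde q(u)\leq\langle Ju,\theta T\theta Ju\rangle_{\mathcal H}$ for
$u\in F$. The max-min principle and Theorem \ref{thm:ALT} now give
\begin{equation}\label{eq:ALT}
\tr\,(\widetilde q_{F,V})_{+}^{\g}\leq\tr\,(\theta T\theta)^{\g}
\leq\tr\,(\theta^{\g}T^{\g}\theta^{\g}).
\end{equation}

It remains to evaluate the last trace. Let $(e_{i})$ be an orthonormal basis of
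$E$ and $(f_{r})$ an orthonormal basis of $\mathcal H_{0}$. Put
\[
\varphi_{ij}(\xi)=\langle e_{i},(B_{\xi})_{+}^{\g}e_{j}\rangle_{\mathcal H_{0}},
\qquad
\phi_{ir}(x)=\langle e_{i},\theta(\cdot,x)^{\g}f_{r}\rangle_{\mathcal H_{0}}.
\]
The compression of the nonnegative operator $\theta^{\g}T^{\g}\theta^{\g}$ to
$f_{r}\otimes L^{2}(U)$ is the finite sum
$\sum_{i,j}\overline{\phi_{ir}}\,\varphi_{ij}(P)\,\phi_{jr}$. By
\eqref{eq:trace},
\[
\tr\,(\theta^{\g}T^{\g}\theta^{\g})
=\sum_{r}\sum_{i,j}\int_{\Xi}\varphi_{ij}\,d\nu
\int_{U}\overline{\phi_{ir}}\,\phi_{jr}\,dx .
\]
Parseval's identity and \eqref{eq:theta} show that
\[
\sum_{r}\int_{U}\overline{\phi_{ir}}\,\phi_{jr}\,dx
=\int_{U}\langle e_{j},\theta(\cdot,x)^{2\g}e_{i}\rangle_{\mathcal H_{0}}\,dx
=\delta_{ij}.
\]
For $i=j$ all terms are nonnegative, and absolute convergence for $i\neq j$
follows by the Cauchy-Schwarz inequality. Therefore
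\[
\tr\,(\theta^{\g}T^{\g}\theta^{\g})=\int_{\Xi}\tr\,(B_{\xi})_{+}^{\g}\,d\nu
\leq\int_{\Xi}R_{\g}(q-\sigma_{\xi};W)\,d\nu .
\]
Together with \eqref{eq:ALT}, this proves the lemma.
\end{proof}

\subsection{Comparison with an abelian fibre}

\begin{lemma}\label{lem:landau}
For every weight $W$ on $M$,
\[
\int_{\Xi}R_{\g}(q-\sigma_{\xi};W)\,d\nu(\xi)
\leq\frac{1}{(2\pi)^{d}}\int_{\R^{d}}R_{\g}(q-c(\xi);W)\,d\xi .
\]
\end{lemma}

\begin{proof}
In case (a) the two sides coincide. In case (b), fix $\zeta\neq0$ and put
\[
\Psi(\kappa)=R_{\g}(q-\kappa b_{1}-|\zeta|^{2}b_{2};W),\qquad \kappa\geq0.
\]
The function $B\mapsto\tr B_{+}^{\g}$ is convex on Hermitian matrices because
$\g\geq1$. So $\Psi$ is a supremum of finite convex functions, and Jensen's
inequality applies to it.

The cubes $Q_{l}=\prod_{i=1}^{m}\big[2l_{i}|\zeta|,(2l_{i}+2)|\zeta|\big)$,
$l\in\mathbb N_{0}^{m}$, partition $[0,\infty)^{m}$. Each has volume
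$(2|\zeta|)^{m}$, and the mean of $t_{1}+\dots+t_{m}$ over $Q_{l}$ is
$(2|l|+m)|\zeta|$. It follows that
\begin{align*}
|\zeta|^{m}\sum_{l}\Psi\big((2|l|+m)|\zeta|\big)
&\leq\frac{1}{2^{m}}\int_{[0,\infty)^{m}}\Psi(t_{1}+\dots+t_{m})\,dt\\
&=\frac{1}{(2\pi)^{m}}\int_{\R^{2m}}\Psi(|\eta|^{2})\,d\eta .
\end{align*}
The equality is obtained with polar coordinates in each of $m$ coordinate
planes. We integrate in $\zeta$ and use \eqref{eq:nu} to conclude.
\end{proof}

\subsection{Absorbing the potential into the weight}
Property (B) concerns the form $q$ itself and says nothing directly about
$q-c(\xi)$ for a fixed $\xi$. After integration in $\xi$, however, there is an
exact identity.

\begin{lemma}\label{lem:scale}
For every weight $W$ on $M$,
\[
\int_{\R^{d}}R_{\g}(q-c(\xi);W)\,d\xi
=\frac{\g}{\g+\frac d2}\int_{\R^{d}}R_{\g+\frac d2}\big(q;W+c(\eta)\big)\,d\eta .
\]
\end{lemma}

\begin{proof}
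We apply \eqref{eq:layer} and Tonelli's theorem, and for fixed $a$ we substitute
$\xi=\sqrt a\,\eta$. Since $c(\sqrt a\,\eta)=a\,c(\eta)$, the left side equals
\begin{multline*}
\g\int_{0}^{\infty}\!\!\int_{\R^{d}}a^{\g-1}\,
n_{+}\big(q-c(\xi)-aW\big)\,d\xi\,da\\
=\g\int_{\R^{d}}\int_{0}^{\infty}a^{\g+\frac d2-1}\,
n_{+}\big(q-a(W+c(\eta))\big)\,da\,d\eta .
\end{multline*}
The function $W+c(\eta)$ is a weight. Applying \eqref{eq:layer} to it, with
$\g+\frac d2$ in place of $\g$, gives the right side.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:ext}}]
Let $V$, $F$ and $W$ be as in Lemma \ref{lem:average}. We combine the three
lemmas and then use property (B) of $M$, with the order $\g+\frac d2$ and the
weights $W+c(\eta)$. This yields
\[
\tr\,(\widetilde q_{F,V})_{+}^{\g}
\leq L_{\g+\frac d2,N}\,\Lambda^{\g+\frac{N+d}{2}}\int_{M}I(s)\dvol(s),
\]
where
\begin{align*}
I(s)&=\frac{\g}{\g+\frac d2}\,\frac{1}{(2\pi)^{d}}
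\int_{\R^{d}}\big(W(s)+c_{s}(\eta)\big)^{-\g-\frac d2}\,d\eta\\
&=\frac{\g}{\g+\frac d2}\,\frac{\pi^{d/2}\,\Gamma(\g)}
{(2\pi)^{d}\,\Gamma(\g+\frac d2)}\,\frac{W(s)^{-\g}}{\sqrt{\det c_{s}}}
=L_{\g,d}\,\frac{W(s)^{-\g}}{\sqrt{\det c_{s}}}.
\end{align*}
By \eqref{eq:LL}, \eqref{eq:W} and the formula for the Riemannian measure of
$\widetilde M$,
\begin{equation}\label{eq:final}
\tr\,(\widetilde q_{F,V})_{+}^{\g}
\leq L_{\g,N+d}\,\Lambda^{\g+\frac{N+d}{2}}\int_{\widetilde M}V^{-\g}\dvol .
\end{equation}
Every function in $C_{0}^{\infty}(\widetilde M)$ is a $C^{1}$-limit of elements
of $C_{0}^{\infty}(M)\otimes C_{0}^{\infty}(U)$ supported in a fixed compact
set. Approximating a basis, we extend \eqref{eq:final} to every
finite-dimensional $F\subset C_{0}^{\infty}(\widetilde M)$. The supremum over
$F$ is property (B) for $\widetilde M$.
\end{proof}

In view of \eqref{eq:split}, the theorem has the following form for groups.

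\begin{corollary}\label{cor:groups}
Let $\mf s=\mf s'\oplus\mf u$ be an orthogonal sum of a subalgebra and an ideal,
and suppose that $S'$ has property {\rm(B)}. Then $S$ has property {\rm(B)} in
each of the following cases:
\begin{itemize}
\item[\rm(a)] $\mf u$ is abelian;
\item[\rm(b)] $\mf u=\mf v\oplus\mf z$ is of Heisenberg type up to a constant
rescaling of its inner product, and every $\Ad(s)$, $s\in S'$, acts by a scalar
on $\mf v$ and by a scalar on $\mf z$.
\end{itemize}
\end{corollary}

\section{Factorization of the Iwasawa Group: Proofs of Theorems
\ref{thm:rank-one}, \ref{thm:higher} and \ref{thm:weighted}}\label{sec:proofs}

The root systems $G_{2}$, $F_{4}$ and $E_{8}$ have no simple root with
coefficient $1$ in the highest root, so we need a separate starting point for
them. It is provided by a weighted version of Theorem \ref{thm:St}.

\begin{lemma}\label{lem:small}
Suppose that the restricted root system of $\X$ is reduced and that all
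multiplicities $m_{\alpha}$ are $1$ or $2$. Then the Iwasawa group of $\X$ has
property {\rm(B)}.
\end{lemma}

\begin{proof}
By \eqref{eq:shift} we may work in $L^{2}(\X,d\mathrm{vol})$ with the form of
$\Delta_{\X}+\rho_{\X}^{2}+\Lambda$. This form is bounded above by that of
$T=(\Delta_{\X}+\rho_{\X}^{2}+\Lambda)_{+}$. Given $F$, let $C$ be a compact set
containing the supports of its elements, and put $\theta=\mathbf 1_{C}V^{-1/2}$.
Arguing as in \eqref{eq:ALT} and using the spherical Plancherel formula
\cite[Ch.~IV]{He2}, we find
\[
\tr\,\big((q_{\Lambda})_{F,V}\big)_{+}^{\g}
\leq\tr\,(\theta^{\g}T^{\g}\theta^{\g})
\leq\int_{\X}V^{-\g}\dvol\cdot
C_{\X}\int_{\mf a^{*}}(\Lambda-|\la|^{2})_{+}^{\g}|\mathbf c(\la)|^{-2}d\la .
\]
Put $\la_{\alpha}=\langle\la,\alpha\rangle/\langle\alpha,\alpha\rangle$. For a
reduced system, the Gindikin-Karpelevich formula \cite[Ch.~IV]{He2} reads
\[
C_{\X}|\mathbf c(\la)|^{-2}=C'\prod_{\alpha\in\Sigma^{+}}
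\left|\frac{\Gamma(i\la_{\alpha}+m_{\alpha}/2)}{\Gamma(i\la_{\alpha})}\right|^{2}.
\]
The factors are $\la_{\alpha}\tanh\pi\la_{\alpha}$ when $m_{\alpha}=1$ and
$\la_{\alpha}^{2}$ when $m_{\alpha}=2$. So the Plancherel density is at most
$\varpi(\la)=C'\prod|\la_{\alpha}|^{m_{\alpha}}$, and it is asymptotic to
$\varpi$ along almost every ray. The function $\varpi$ is homogeneous of degree
$N-\dim\mf a$.

Let $p_{t}$ be the heat kernel of $\X$. By dominated convergence,
\[
\int_{\mf a^{*}}e^{-|\la|^{2}}\varpi(\la)\,d\la
=\lim_{t\to0}t^{N/2}p_{t}(o,o)=(4\pi)^{-N/2}.
\]
By homogeneity, $\varpi(\la)\,d\la$ and the measure $(2\pi)^{-N}d\xi$ on
$\R^{N}$ therefore give the same integral to every radial function. In
particular,
$\int(\Lambda-|\la|^{2})_{+}^{\g}\varpi(\la)\,d\la=L_{\g,N}\Lambda^{\g+N/2}$,
and the lemma follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:weighted}}]
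By \eqref{eq:shift}, the numbers \eqref{eq:aj} are the numbers
$a_{j}(q_{\Lambda};V)$ of the solvable group $S$ isometric to $\X$. We must
therefore show that $S$ has property (B).

Suppose first that $\X$ is a Damek-Ricci space. The group $\R$ has property (B)
by Corollary \ref{cor:groups}(a) with $S'$ trivial. Corollary
\ref{cor:groups}(b), with $\mf s'=\R H$ and $\mf u=\mf v\oplus\mf z$, then gives
property (B) for $S$.

Now let $\X$ be a symmetric space with no factor in \eqref{eq:list}. Write
$\X=\X_{0}\times\X_{1}$, where $\X_{0}$ is the product of the irreducible
factors whose restricted root system is $G_{2}$, $F_{4}$ or $E_{8}$. Either of
$\X_{0}$, $\X_{1}$ may be a point. We use the tables in \cite[Ch.~X]{He1}. They
show that the groups with these three root systems are the split and complex
forms of $G_{2}$, $F_{4}$ and $E_{8}$, together with $E_{6(2)}$, $E_{7(-5)}$ and
$E_{8(-24)}$. Only the last two have a multiplicity greater than $2$, and they
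are excluded. By Lemma \ref{lem:small}, the Iwasawa group $S_{0}$ of $\X_{0}$
has property (B). The same tables show that every irreducible component of the
root system $\Sigma$ of $\X_{1}$ is either $BC_{1}$ or one of
\begin{equation}\label{eq:types}
A_{\ell},\quad B_{\ell},\quad C_{\ell},\quad D_{\ell},\quad E_{6},\quad E_{7}.
\end{equation}

Let $\Pi$ be the set of simple roots of $\Sigma$, and let $\mf a_{1}$ be the
Cartan subspace of $\X_{1}$. For $I\subset\Pi$, let $\Sigma_{I}^{+}$ be the set
of positive roots in the span of $I$. Let $S_{I}$ be the subgroup of $S$ with
Lie algebra
\[
\mf s_{I}=\mf s_{0}\oplus\mf a_{1}\oplus
\bigoplus_{\beta\in\Sigma_{I}^{+}}\mf g_{\beta},
\]
with the induced metric. Then $S_{\Pi}=S$. We prove by induction on $|I|$ that
$S_{I}$ has property (B). For $I=\emptyset$ this is Corollary
\ref{cor:groups}(a) with $\mf s'=\mf s_{0}$ and $\mf u=\mf a_{1}$.

Let $I\neq\emptyset$ and $\alpha\in I$. Let $\mf u_{\alpha}$ be the sum of the
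spaces $\mf g_{\beta}$, $\beta\in\Sigma_{I}^{+}$, for which $\alpha$ has a
positive coefficient in $\beta$. This is an ideal of $\mf s_{I}$, and
\[
\mf s_{I}=\mf s_{I\setminus\{\alpha\}}\oplus\mf u_{\alpha}
\]
is an orthogonal sum. It suffices to choose $\alpha$ so that Corollary
\ref{cor:groups} applies. Take a connected component $I'$ of the Dynkin diagram
of $I$. There are two possibilities.

If $I'=\{\alpha\}$ comes from a component of $\Sigma$ of type $BC_{1}$, then
$\mf u_{\alpha}=\mf g_{\alpha}\oplus\mf g_{2\alpha}$ is of Heisenberg type up to
scaling. The elements of $\mf a_{1}$ act by scalars on $\mf g_{\alpha}$ and on
$\mf g_{2\alpha}$. The other summands of $\mf s_{I\setminus\{\alpha\}}$ belong
to other factors of $\X$ and commute with $\mf u_{\alpha}$. So Corollary
\ref{cor:groups}(b) applies.

Otherwise $I'$ is a connected subdiagram of one of the diagrams
\eqref{eq:types}, and is therefore again of one of these types. In each of them,
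some simple root $\alpha$ has coefficient $1$ in the highest root. The
coefficient of this $\alpha$ in every element of $\Sigma_{I}^{+}$ is then $0$ or
$1$. Hence $\mf u_{\alpha}$ is abelian and Corollary \ref{cor:groups}(a)
applies. This completes the induction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{thm:rank-one} and
\ref{thm:higher}}]
Choose a positive continuous function $V_{0}$ with
$\int_{\X}V_{0}^{-\g}\dvol<\infty$. For $t>0$ consider the weight
\[
V=\mathbf 1_{\Omega}+tV_{0}\mathbf 1_{\X\setminus\Omega}.
\]
For the moment, let $\la_{j}(\Omega)$ denote the min-max values of the Dirichlet
Laplacian. Restricting the supremum in \eqref{eq:aj} to
$F\subset C_{0}^{\infty}(\Omega)$ gives
$a_{j}\geq\Lambda+\rho_{\X}^{2}-\la_{j}(\Omega)$. By Theorem
\ref{thm:weighted},
\[
\sum_{j}\big(\Lambda+\rho_{\X}^{2}-\la_{j}(\Omega)\big)_{+}^{\g}
\leq L_{\g,N}\Lambda^{\g+\frac N2}
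\Big(|\Omega|+t^{-\g}\int_{\X}V_{0}^{-\g}\dvol\Big).
\]
Letting $t\to\infty$ we obtain \eqref{eq:BLY}. The sum is finite for every
$\Lambda$, so $\la_{j}(\Omega)\to\infty$ and the min-max values are indeed the
eigenvalues.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:LY}}]
By \eqref{eq:BLY} with $\g=1$, for every $\Lambda>0$,
\[
\sum_{j=1}^{k}\big(\la_{j}(\Omega)-\rho_{\X}^{2}\big)
\geq k\Lambda-\frac{2}{N+2}\,\frac{\omega_{N}|\Omega|}{(2\pi)^{N}}\,
\Lambda^{1+\frac N2}.
\]
For $\Lambda=4\pi^{2}\big(k/(\omega_{N}|\Omega|)\big)^{2/N}$ the right side is
$\frac{N}{N+2}k\Lambda$.
\end{proof}

\section{Lieb-Thirring Inequalities: Proof of Theorem
\ref{thm:LT}}\label{sec:LT}

Here the group is factored from the opposite end, one line at a time. For a
simply connected solvable group $S$ of dimension $N$ with an arbitrary
left-invariant metric, let $H_{S}$ be the operator in $L^{2}(S,\mu)$ associated
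with the closure of the form $\int|\nabla u|^{2}d\mu$.

\begin{lemma}\label{lem:LT}
If $\g\geq3/2$ and $\Phi\geq0$ is continuous with compact support, then
\[
\tr\,(H_{S}-\Phi)_{-}^{\g}\leq L_{\g,N}\int_{S}\Phi^{\g+\frac N2}\dvol .
\]
\end{lemma}

\begin{proof}
We use induction on $N$. For $N=0$ there is equality. Let $N\geq1$. Since
$\mf s$ is solvable, it has a hyperplane $\mf u$ containing $[\mf s,\mf s]$.
This hyperplane is an ideal, and its orthogonal complement is a one-dimensional
subalgebra. By \eqref{eq:split},
\[
S=\R\times U,\qquad g=dt^{2}\oplus g_{t},\qquad d\mu=dt\,d\mu_{U},
\]
and the Riemannian measure is $dt\,d\mathrm{vol}_{g_{t}}$.

Let $H_{t}$ be the operator $H_{U}$ for the metric $g_{t}$, acting in the fixed
space $L^{2}(U,\mu_{U})$, and set
\[
\mathcal W(t)=\big(H_{t}-\Phi(t,\cdot)\big)_{-}.
\]
The forms of the $H_{t}$ have a common domain. As $t\to t_{0}$, the ratio of the
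forms of $H_{t}$ and $H_{t_{0}}$ tends to $1$ uniformly. Hence
$H_{t}-\Phi(t,\cdot)$ is continuous in the norm resolvent sense, and
$\mathcal W(t)$ is continuous in norm. The induction hypothesis at order
$\g+\frac12$ gives
\[
\tr\mathcal W(t)^{\g+\frac12}\leq L_{\g+\frac12,N-1}
\int_{U}\Phi(t,\cdot)^{\g+\frac N2}\,d\mathrm{vol}_{g_{t}}.
\]
In the sense of forms, $H_{S}-\Phi\geq-\frac{d^{2}}{dt^{2}}-\mathcal W$. The
lemma now follows from the min-max principle, Theorem \ref{thm:LW} and
\eqref{eq:LL}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:LT}}]
By \eqref{eq:shift}, Lemma \ref{lem:LT} is the required inequality for
continuous $\Phi$ with compact support. For general $\Phi$, the left side is the
supremum, over finite-dimensional $F\subset C_{0}^{\infty}(\X)$, of the same
trace for the form restricted to $F$. For fixed $F$ this trace is continuous in
$\Phi\in L^{\g+N/2}(\X)$, so the inequality extends by density. Taking
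$\Phi=\Lambda\mathbf 1_{\Omega}$ and $F\subset C_{0}^{\infty}(\Omega)$ gives
\eqref{eq:BLY}. The constant and the shift are optimal because they are optimal
in \eqref{eq:BLY}.
\end{proof}

\end{document}
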